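\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\tf}{t_{\mathbf f}}

\begin{document}

\title{Regularity of the Steady Boltzmann Equation\\ at Finite Optical Thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regularity theory for the Boltzmann equation with boundaries starts from a pointwise bound on the solution, which is missing far from equilibrium. We study the steady hard sphere equation in a bounded three dimensional domain, with diffuse reflection at a wall of arbitrary temperature and tangential velocity. We show that the pointwise bound follows from a bound on the optical thickness, that is, on the integrals of a weighted density along straight lines. This quantity is invariant under the spatial scaling of the equation, and it need not be small. Integrable solutions with finite optical thickness and enough velocity moments are continuous away from the grazing trajectories, and they obey a Harnack inequality with Gaussian profiles. As an application we construct such solutions with every value of the optical thickness, for all wall data and without truncating the collision operator.
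\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A time independent state of a gas of hard spheres in a vessel $\Omega$ is a function $F(x,v)\ge0$ that solves
\begin{equation}\label{BE}
v\cdot\nabla_xF=Q_+(F,F)-\nu_FF,\qquad (x,v)\in\Omega\times\R^3 .
\end{equation}
Here
\[
Q_+(f,g)(v)=\int_{\R^3}\int_{\Sp}|v-u|f(v')g(u')\dd\sigma\dd u,\qquad \nu_f(v)=\int_{\R^3}|v-u|f(u)\dd u,
\]
with $v'=\frac{v+u}2+\frac{|v-u|}2\sigma$ and $u'=v+u-v'$. The measure $\mathrm d\sigma$ is uniform and has total mass one. The operator $Q_+$ is symmetric, and
\begin{equation}\label{weak}
\int Q_+(f,g)\varphi\dd v=\iiint|v-u|f(v)g(u)\varphi(v')\dd\sigma\dd u\dd v .
\end{equation}

We assume that $\Omega\subset\R^3$ is bounded, connected and of class $C^2$, with outward normal $n(x)$. We write $\gamma_-$, $\gamma_+$ and $\gamma_0$ for the parts of $\partial\Omega\times\R^3$ where $n\cdot v$ is negative, positive and zero. The wall has a continuous temperature $T(x)>0$ and a continuous velocity $U(x)$ with $U\cdot n=0$. Nothing is assumed about their size or oscillation. On $\gamma_-$ we impose diffuse reflection:
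\begin{equation}\label{BC}
F=\mu_x(v)\,\J F(x),\qquad \mu_x(v)=\frac{e^{-|v-U(x)|^2/2T(x)}}{2\pi T(x)^2},\qquad \J F(x)=\int_{n\cdot v>0}F\,(n\cdot v)\dd v .
\end{equation}

Guo, Kim, Tonon and Trescases \cite{GKTT} proved weighted $C^1$ regularity for the evolution problem in strictly convex domains. Their argument takes a weighted $L^\infty$ bound as input, which they have for a short time, or near a Maxwellian by \cite{Guo}. The steady theory has the same structure. Bounded solutions have been constructed by perturbation, for nearly isothermal walls \cite{Gui,EGKM,DHWZ,Med}, for slow Couette flow \cite{CZ} and in small domains \cite{CHKS}, and their regularity is studied in \cite{CHK,CK}. For large data, Arkeryd and Nouri constructed $L^1$ solutions in a slab \cite{AN1,AN2}. They also treated several dimensions, with a collision operator truncated at small velocities \cite{AN3}. These solutions are not known to be bounded. Conditional bounds for large solutions of the evolution problem, such as \cite{GPV,HJKLP} with cutoff and \cite{IS} without, assume that some velocity integral is bounded uniformly in $x$.

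We ask which weaker bound rules out singularities. If $F$ solves \eqref{BE}, so does $\lambda F(\lambda x,v)$. Bounds that are uniform in $x$ are subcritical for this scaling, the total mass is supercritical, and integrals along lines are invariant.

\begin{definition}[Optical thickness]
Fix a continuous weight $w$ on $\R^3\setminus\{0\}$ such that
\[
1+|v|\le w(v)\le C\big(|v|+|v|^{-1/3}\big),\qquad \lim_{v\to0}w(v)=\infty .
\]
For $F\ge0$ put
\[
\omega_F(x)=\int_{\R^3}w(v)F(x,v)\dd v,\qquad \N(F)=\operatorname*{ess\,sup}_{\text{lines }\ell}\int_{\ell\cap\Omega}\omega_F .
\]
\end{definition}

With $w=1+|v|$, the number $\N(F)$ is comparable to the largest number of mean free paths that a particle of unit speed meets along a line. It is thus an inverse Knudsen number. We need $w$ to be unbounded at the origin, but it may grow as slowly as we like, and it may equal $1+|v|$ outside an arbitrarily small ball.

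Let $\tb(x,v)=\inf\{s>0:x-sv\notin\Omega\}$ and $\xb=x-\tb v$. Given a collision frequency $\nu$, a source $q$ and a wall flux $j$, set
\[
\T_\nu(q,j)(x,v)=E(\tb)\,j(\xb)\mu_{\xb}(v)+\int_0^{\tb}E(s)\,q(x-sv,v)\dd s,\qquad E(s)=e^{-\int_0^s\nu(x-s'v,v)\dd s'} .
\]

\begin{definition}
A \emph{solution} of \eqref{BE}, \eqref{BC} is a measurable $F\ge0$ with $\iint\nu_FF<\infty$ such that, for some $0\le j\in L^1(\partial\Omega)$,
\[
F=\T_{\nu_F}\big(Q_+(F,F),j\big),\qquad j=\J F\qquad\text{a.e.}
\]
The trace on $\gamma_+$ is given by the first formula.
\end{definition}

Let $\mathfrak S$ consist of $\gamma_0$ and of all $(x,v)$ with $v\neq0$ and $(\xb,v)\in\gamma_0$. In a strictly convex domain $\mathfrak S=\gamma_0$. In other domains one expects discontinuities on $\mathfrak S$, see \cite{Kim}.

\bigskip
\noindent\textbf{\large 1. Regularity at Finite Optical Thickness}
\medskip

\begin{theorem}\label{reg}
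Let $F$ be a solution with $\N(\la v\ra^2F)<\infty$ and $\iint\la v\ra^k\nu_FF<\infty$ for all $k$, where $\la v\ra=(1+|v|^2)^{1/2}$. After a change on a null set, $F$ is continuous on $(\bar\Omega\times\R^3)\setminus\mathfrak S$. On this set
\begin{equation}\label{harnack}
C^{-1}m(F)\,e^{-C|v|^2}\le F(x,v)\le C\,m(F)\,e^{-|v|^2/C},\qquad m(F)=\iint F\dd x\dd v .
\end{equation}
The constant $C$ depends only on $\Omega,T,U,w$ and an upper bound for $\N(F)$.
\end{theorem}

In particular $F$ satisfies \eqref{BE} classically along every trajectory outside $\mathfrak S$. The additional moments in the hypothesis are used only qualitatively.

The hypothesis allows the density to be singular like $|x|^{-1}|\log|x||^{-2}$, and it just excludes the self-similar rate $|x|^{-1}$. It gives no smallness at small scales: a cloud of radius $r$ and density $1/r$ has the same thickness for every $r$. In this respect the theorem resembles the $L^3$ criterion for the Navier--Stokes equations \cite{ESS}, although the proofs are unrelated. To our knowledge it is the first regularity criterion for the steady Boltzmann equation in three dimensions that is invariant under the spatial scaling and involves no smallness.

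The main task is to exclude such clouds, and this is done by Theorem \ref{nc} below. Once they are excluded, the compactness of the gain term turns a bound $F\le AW$, for a suitable weight $W(v)$, into $F\le(\delta A+C)W$ with $\delta$ small. This proves \eqref{harnack} for solutions known to be bounded. For an unbounded solution the same step, applied to $\min\{F,AW\}$, shows that the part of $F$ above the level $A$ must decay extremely slowly in $A$. A second argument shows that it decays at a definite rate, so it vanishes.

\bigskip
\noindent\textbf{\large 2. Non-concentration Estimate}
\medskip

Fix a background gas $G\ge0$ and a wall source $j_0\ge0$, and write $\nu=\nu_G$. Consider the linear problem
\begin{equation}\label{L}
H=\T_\nu(q,j),\qquad q=Q_+(G,H),\qquad j=j_0+\J\T_\nu(q,0).
\end{equation}
It describes a tagged particle that is injected at the wall, is scattered by $G$ and by the wall, and is removed after its first collisionless flight from wall to wall. If $\N(G)<\infty$, it has exactly one solution with $q$ and $j$ integrable (Proposition \ref{lin}).

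\begin{theorem}\label{nc}
Let $\N(G)\le M$ and $0\le j_0\in L^\infty(\partial\Omega)$. For all $x_0\in\bar\Omega$ and $R>0$ the solution of \eqref{L} satisfies
\[
\int_{\Omega\cap B_R(x_0)}\omega_H\dd x\le C\|j_0\|_\infty R^{9/4},
\]
where $C$ depends only on $\Omega,T,U,w,M$.
\end{theorem}

No regularity is required of $G$. A bound on the thickness of $H$ would give only $R^2$, so the theorem breaks the scaling. Its proof has three ingredients.

First, the particle has a positive chance to escape at each flight, so its number of collisions has an exponential tail. Second, after a collision its velocity is uniform on a sphere, so it is aimed at a target of angular size $t$ with probability at most $Ct^{3/2}$. The critical exponent is $1$. We record this gain by a negative power of the angular momentum about $x_0$, which is constant between collisions. Third, the lines through $x_0$ cross all dyadic shells around $x_0$. Hence $G$ is thin on average at all but boundedly many scales. At a thin scale a long flight rarely ends in a collision, and many consecutive short flights are unlikely by the first ingredient. Each of the other scales costs a constant factor.

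\bigskip
\noindent\textbf{\large 3. Existence for Arbitrary Wall Data}
\medskip

\begin{theorem}\label{ex}
For every $M\in(0,\infty)$ and $m_*\in(0,\infty]$ there is a solution $F$, continuous outside $\mathfrak S$ and satisfying \eqref{harnack}, such that
\[
\max\Big\{\frac{\N(F)}{M},\frac{m(F)}{m_*}\Big\}=1 .
\]
\end{theorem}

Taking $m_*=\infty$, we see that every optical thickness is attained. For finite $m_*$ we obtain an alternative. Either there is a bounded solution of mass $m_*$, or there are solutions of smaller mass and arbitrarily large thickness. By \eqref{harnack} the first case occurs when $m_*$ is small. We do not know whether the second case can occur, so we do not prescribe an arbitrary total mass. We also do not address uniqueness or derivatives.

Several ideas come from earlier work. Prescribing a weighted mass adapted to the collision frequency, and using it to control the attenuation along a ray, goes back to \cite{AN1,AN2}. In a slab that weighted mass is the analogue of $\N$. Our estimates of $Q_+$ build on Carleman's representation \cite{Car}, on the pointwise theory of \cite{Ark,GPV} and on the compactness found by Lions \cite{Lio}. Lemma \ref{life} is a standard drift argument \cite{MT}, and the lower bound in Lemma \ref{wall} is a Doeblin condition of the type proved in \cite{CPSV}.

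\section{Preliminary}

From now on $M>0$ is fixed. Constants $C,c>0$ depend only on $\Omega,T,U,w,M$, and subscripts show any further dependence. Functions of $x$ are extended by zero outside $\Omega$. We put
\[
W_k(v)=\frac1{|v|\la v\ra^k},\qquad\|f\|_k=\operatorname*{ess\,sup}\frac{|f|}{W_k},\qquad \chi(t)=\sup_{|v|\le t}\frac1{w(v)},\qquad Ih(x)=\int_\Omega\frac{h(y)\dd y}{|x-y|^2}.
\]
The letter $k$ denotes a number $k\ge8$, so that $\omega_f\le C\|f\|_k$. Note that $\chi(t)\to0$ as $t\to0$.

If $\N(G)\le M$, every mollification of $G$ in $x$ has thickness at most $M$ on all lines. By Fatou's lemma so has their lower limit along a sequence, which equals $G$ a.e. We always use this representative. Since $\nu_G\le(1+|v|)\omega_G$, we have for all $x$ and $v\ne0$
\begin{equation}\label{thick}
\int_\R\nu_G(x+sv,v)\dd s\le M\Big(1+\frac1{|v|}\Big),\qquad I\omega_G(x)\le2\pi M,\qquad\int_\Omega\omega_G\le C\N(G).
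\end{equation}
For $h,p,\varphi\ge0$ and $\tf(x,v)=\tb(x,-v)$, standard changes of variables give
\begin{gather}
\int_{\R^3}p(|v|)\int_0^{\tb}h(x-sv)\dd s\dd v\le Ih(x)\int_0^\infty p(r)\,r\dd r,\label{polar}\\
\iint_{\Omega\times\R^3}\varphi\dd x\dd v=\int_{\gamma_-}\int_0^{\tf}\varphi(x+sv,v)\dd s\,|n\cdot v|\dd S_x\dd v.\label{chord}
\end{gather}

Carleman's representation \cite{Car} reads
\begin{equation}\label{carl}
Q_+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(v+z)}{|z|}\int_{y\perp z}g(v+y)\dd y\dd z=\frac1\pi\int_{\Sp}a_f\,\mathcal Ra_g\dd e .
\end{equation}
Here $a_f(e)=\int_0^\infty f(v+re)\,r\dd r$, and $\mathcal Ra(e)$ is the integral of $a$ over the great circle orthogonal to $e$. On spherical harmonics of degree $l$, $\mathcal R$ is multiplication by $2\pi P_l(0)$, which tends to zero. Thus $\mathcal R$ is compact on $L^2(\Sp)$. More precisely, it is the sum of an operator of arbitrarily small norm and an operator with bounded kernel.

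Let $Q_\flat(f,g)$ be the part of \eqref{carl} with $|y|\le|z|$. The measure $|z|^{-1}\mathrm dy\dd z$ is symmetric in $(y,z)$, so $Q_+(f,g)=Q_\flat(f,g)+Q_\flat(g,f)$. The integral of $|u|^{-1}$ over any planar disc of radius $r$ is at most $2\pi r$. Hence
\begin{equation}\label{flat}
Q_\flat(f,g)\le2\|f\|_{L^1}\|g\|_0 .
\end{equation}
We also note that for $y\perp z$
\begin{equation}\label{energy}
|v+y|^2+|v+z|^2=|v|^2+|v+y+z|^2\ge|v|^2 .
\end{equation}

\begin{lemma}\label{gain}
There is an absolute constant $C_0$ such that, for functions of $v$ with $0\le f,g\le AW_k$ and every $\eps>0$,
\begin{align}
\la v\ra^kQ_+(f,g)&\le\frac{C_0}kA(\omega_f+\omega_g)+C_k\,\omega_f\omega_g,\label{Qa}\\
\la v\ra^4Q_+(f,g)&\le\eps A(\omega_f+\omega_g)+C_{k,\eps}\,\omega_f\omega_g,\label{Qb}\\
\omega_f\omega_g&\le\eps A(\omega_f+\omega_g)+C_\eps\int Q_+(f,g)\dd v.\label{Qc}
\end{align}
If $0\le f_n,g_n\le AW_k$ converge weakly to $f,g$, and $v_n\to v$, then $Q_+(f_n,g_n)(v_n)\to Q_+(f,g)(v)$.
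\end{lemma}

\begin{proof}
\textit{Step 1.} We claim that for all $v$
\begin{equation}\label{Q0}
Q_\flat(f,g)\le\eps A(\omega_f+\omega_g)+C_\eps\,\omega_f\omega_g .
\end{equation}
Take $\delta<1$ and split the integral into four regions.

(a) $|z|\le\delta^2$. If $|v|\le2\delta$, then $|v+z|\le3\delta$, and \eqref{flat} gives the bound $2\chi(3\delta)A\omega_f$. Otherwise $g(v+y)\le A/\delta$, which gives $\delta A\omega_f$.

(b) $|z|\ge\delta^2$ and $\min\{|y|,|v+y|\}\le\delta^3$. The inner integral is at most $4\pi\delta^3A$, which gives $4\delta A\omega_f$.

(c) $|v+z|\le\delta^3$. By \eqref{flat} this gives $2\chi(\delta^3)A\omega_f$.

(d) In the remaining region $|y|,|z|,|v+y|,|v+z|\ge\delta^3$. Its contribution is at most $\frac1\pi\int a\,\mathcal Rb$, where $a,b$ are defined like $a_f,a_g$ with these restrictions. We have $\|a\|_{L^1}\le\delta^{-3}\omega_f$. By Cauchy--Schwarz in $r$,
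\[
\|a\|_{L^2}^2\le\|f\|_{L^1}\,\delta^{-3}A\sup_e\int_\R\la v+re\ra^{-k}\dd r\le\pi\delta^{-3}A\omega_f .
\]
The same holds for $b$ and $g$. The splitting of $\mathcal R$ bounds this region by $\eps'\delta^{-3}A(\omega_f\omega_g)^{1/2}+C_{\eps'}\delta^{-6}\omega_f\omega_g$ for any $\eps'>0$. Choosing $\delta$ and then $\eps'$ proves \eqref{Q0}.

\textit{Step 2.} Let $|v|\ge k$. Write $f=f_1+f_2$, where $f_1(u)=f(u)\mathbf 1_{|u|\le|v|/k}$, and split $g$ likewise. In $Q_+(f_1,g)(v)$ we have $|z|\ge|v|/2$. By \eqref{energy}, the plane of integration has distance $h\ge|v|(1-k^{-2})^{1/2}$ from the origin. The integral of $W_k$ over it is $2\pi\int_h^\infty\la s\ra^{-k}\dd s\le2\pi h^{1-k}/(k-1)$. Since $\la v\ra^k\le2|v|^k$, the quantity $\la v\ra^kQ_+(f_1,g)$ is at most an absolute constant times $A\omega_f/k$. The term $Q_+(f,g_1)$ is symmetric to this one.

Next, $\|f_2\|_0\le A(k/|v|)^k$ and $\|f_2\|_{L^1}\le k\omega_f/|v|$, and the same holds for $g_2$. So \eqref{flat} gives $\la v\ra^kQ_+(f_2,g_2)\le C_k|v|^{-1}A(\omega_f+\omega_g)$. Therefore, for $|v|$ large in terms of $k$,
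\[
\la v\ra^kQ_+(f,g)\le\frac{C_0}kA(\omega_f+\omega_g).
\]
Using \eqref{Q0} on a sufficiently large ball, we obtain \eqref{Qa} and \eqref{Qb}.

\textit{Step 3.} Write $\omega_f\omega_g=\iint w(v)w(u)f(v)g(u)$. The integral of $wW_k$ over any ball of radius $\delta$, and over $\{|u|\ge1/\delta\}$, is at most $C\delta$. So the region where one of $|v-u|,|v|,|u|,|v|^{-1},|u|^{-1}$ is below $\delta$ contributes at most $C\delta A(\omega_f+\omega_g)$. Elsewhere $w(v)w(u)\le C\delta^{-3}|v-u|$. Now \eqref{Qc} follows from \eqref{weak}.

\textit{Step 4.} By Cauchy--Schwarz, $f\mapsto a_f$ is bounded from $L^2(\la u\ra^2\mathrm du)$ to $L^2(\Sp)$. The translates $f_n(\cdot+v_n-v)$ converge weakly to $f$ in the first space, and similarly for $g_n$. The last assertion follows from \eqref{carl} and the compactness of $\mathcal R$.
\end{proof}

In particular $Q_+(f,g)\le C_k\|f\|_k\|g\|_k\la v\ra^{-k}$, and the functions $Q_+(f,g)$ with $0\le f,g\le AW_k$ are equicontinuous on bounded sets.

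We turn to the wall-to-wall operator $\cP_\nu j=\J\T_\nu(0,j)$. Let $\mathcal O$ be the open set of pairs $(x,y)\in\partial\Omega\times\partial\Omega$, $x\ne y$, whose open segment lies in $\Omega$ and is transversal to $\partial\Omega$ at both ends. By Sard's theorem, $\{v:(x,v)\in\mathfrak S\}$ is a null set for every $x\in\bar\Omega$. Polar coordinates then show that $\cP_\nu$ has the kernel $\kappa\,a_\nu$, where $e=(x-y)/|x-y|$ and
\[
\kappa(x,y)=\mathbf 1_{\mathcal O}\frac{|n(x)\cdot e|\,|n(y)\cdot e|}{|x-y|^2},\qquad a_\nu(x,y)=\int_0^\infty r^3\mu_y(re)\exp\Big(-\frac1r\int_{[y,x]}\nu(\cdot,re)\Big)\dd r .
\]
The function $\kappa$ is lower semicontinuous and $\int\kappa(x,y)\dd S_y=\pi$. It is bounded because $\partial\Omega$ is $C^2$.

\begin{lemma}\label{wall}
Let $\nu=\nu_G$ with $\N(G)\le M$, and let $j\ge0$. Then $\cP_\nu j\le C\int j$. If $j\ge\cP_\nu j$, then $j\ge c\int j$.
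\end{lemma}

\begin{proof}
By \eqref{thick}, $c\le a_\nu\le C$ on $\mathcal O$. This gives the first bound. Call two boundary points equivalent if they are joined by a chain of pairs in $\mathcal O$. Every point belongs to a pair in $\mathcal O$, and $\mathcal O$ is open. So each class is open, and it is a union of components of $\partial\Omega$.

Suppose there are several classes. Take a shortest segment from one class to the rest of $\partial\Omega$. It is normal at both ends, and its interior avoids $\partial\Omega$. Since $\Omega$ is connected, the Jordan--Brouwer theorem shows that a segment outside $\Omega$ with these properties ends on the component where it starts. So our segment lies in $\Omega$, and its ends form a pair in $\mathcal O$. This is a contradiction.

Thus for every $(x,y)$ some iterated kernel $\kappa^{(l)}(x,y)$ is positive. These kernels are lower semicontinuous, so by compactness $\sum_{l\le l_0}\kappa^{(l)}\ge c$ for some $l_0$. If $j\ge\cP_\nu j$, then $j(x)\ge c^l\int\kappa^{(l)}(x,y)j(y)\dd S_y$ for every $l$, and the second bound follows.
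\end{proof}

Call $(\nu,q)$ \emph{admissible} if $0\le\nu\le A\la v\ra$ and $0\le q\le A\la v\ra^{-8}$ for some $A$, and the functions $\nu(x,\cdot),q(x,\cdot)$ are equicontinuous on bounded sets. For example, $(\nu_G,Q_+(G,H))$ is admissible if $\|G\|_k$ and $\|H\|_k$ are finite.

\begin{lemma}\label{stab}
Let $(\nu,q)$ be admissible.

(i) Let $(\nu_n,q_n)$ be admissible with a common $A$, and converge to $(\nu,q)$ locally uniformly in $v$ for a.e.\ $x$. Then
\[
\sup_{|j|\le A}\ \sup_{x\in\bar\Omega}\int w\,\big|\T_{\nu_n}(q_n,j)-\T_\nu(q,j)\big|\dd v\to0 .
\]

(ii) If $j$ is continuous, then $x\mapsto\T_\nu(q,j)(x,\cdot)$ is continuous from $\bar\Omega$ to $L^1(w\dd v)$.

(iii) $\cP_\nu$ is compact from $L^\infty(\partial\Omega)$ to $C(\partial\Omega)$.
\end{lemma}

\begin{proof}
(i) All the functions are bounded by $C_AW_8$, so it suffices to integrate over $\delta\le|v|\le1/\delta$. There the difference is at most $C_{A,\delta}\int_0^{\tb}h_n(x-sv)\dd s$, where $h_n=\sup_{|v|\le1/\delta}(|\nu_n-\nu|+|q_n-q|)$. The functions $h_n$ tend to zero boundedly a.e., so $\sup Ih_n\le C\|h_n\|_{L^4}\to0$. Now use \eqref{polar}.

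For (ii) and (iii), mollification in $x$ and (i) allow us to assume that $\nu$ and $q$ are continuous. Then $\T_\nu(q,j)$ is continuous at each $(x,v)\notin\mathfrak S$ with $v\ne0$, because $\tb$ is. Dominated convergence gives (ii). By Scheff\'e's lemma, $x\mapsto\kappa(x,\cdot)$ is continuous into $L^1(\partial\Omega)$. Since $a_\nu$ is bounded and continuous on $\mathcal O$, the same is true of $\kappa a_\nu$. The Arzel\`a--Ascoli theorem gives (iii).
\end{proof}

\section{The Tagged Particle Problem}

In this section and the next, $\N(G)\le M$ and $\nu=\nu_G$. We define a Markov chain whose states are pairs $(x,v)$ in $\Omega\times(\R^3\setminus\{0\})$ or in $\gamma_-$. From such a state the particle moves along $x+sv$ until the first of two events.

\begin{itemize}
\item It collides with a partner $u$, at rate $|v-u|G(x+sv,u)\dd u$. The next state is the point of collision with the velocity $v'$, where $\sigma$ is uniform.
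\item It reaches the wall at a point $z$. If $x\in\Omega$, the next state is $z$ with a velocity of law $\mu_z(v)|n\cdot v|\dd v$ on $\{n\cdot v<0\}$. If $x\in\partial\Omega$, the particle is removed.
\end{itemize}

Let $K\varphi(x,v)$ be the expectation of $\varphi$ at the next state, with the value zero on removal.

For $0<\eta\le1$, call a collision \emph{narrow} if $|v-u|<\eta(1+|v|)$, and \emph{wide} otherwise. Let $K_\eta$ be the part of $K$ due to narrow collisions. A \emph{spread law} at a point $x$ is the law $\pi$ of the new velocity, either at a wall reflection or at a wide collision with given $(v,u)$.

Fix $x_0\in\bar\Omega$ and $0<R\le\infty$. Let $L=|(x-x_0)\wedge v|$, so that $b=L/|v|$ is the distance from $x_0$ to the line of flight. For $1\le\vartheta\le7/5$ define
\[
\psi_\vartheta(x,v)=\Big(\frac{1+|v|}{|v|+L/R}\Big)^\vartheta=\Big(1+\frac1{|v|}\Big)^\vartheta\Big(1+\frac bR\Big)^{-\vartheta},\qquad D(x)=1+\frac{|x-x_0|}R .
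\]
We write $\psi=\psi_{4/3}$, and $\zeta(v)=(1+1/|v|)^{4/3}$ for the case $R=\infty$. The weight $\psi_\vartheta$ is constant along each flight and nondecreasing in $R$. Moreover
\begin{equation}\label{psi}
\psi_\vartheta\ge D^{-\vartheta},\qquad\psi_\vartheta\ge3^{-\vartheta}\big(1+|v|^{-1}\big)^\vartheta\quad\text{if }b\le2R .
\end{equation}

\begin{lemma}\label{one}
(i) A spread law at $x$ satisfies $\int\psi_\vartheta(x,v)\dd\pi(v)\le C_\eta D(x)^{-\vartheta}$. For a wall reflection the constant does not depend on $\eta$.

(ii) A spread law satisfies $\pi\{v/|v|\in S\}\le C_\eta|S|^{1/2}$ for every Borel set $S\subset\Sp$.

(iii) $K_\eta\psi_\vartheta\le\epsilon(\eta)\psi_\vartheta$, where $\epsilon(\eta)=C\big(\sqrt\eta+\chi(3\sqrt\eta)\big)$.
\end{lemma}

\begin{proof}
Let $P$ be an orthogonal projection onto a plane. The law of $P\sigma$ has density $\frac1{2\pi}(1-|y|^2)^{-1/2}$ on the unit disc, so it gives mass at most $Ct^{3/2}$ to any disc of radius $t$. Since $\vartheta<3/2$, it follows that $\int|P(o+\varrho\sigma)|^{-\vartheta}\dd\sigma\le C(|Po|+\varrho)^{-\vartheta}$. With $o=(v+u)/2$ and $\varrho=|v-u|/2$ we get
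\[
\int|Pv'|^{-\vartheta}\dd\sigma\le C\big(|Pv|+|v-u|\big)^{-\vartheta}.
\]
We apply this twice, once with a plane containing $v$ and once with the plane orthogonal to $x-x_0$, and keep the better bound. As $|v'|\le|v|+|v-u|$, we find
\begin{equation}\label{key}
\int\psi_\vartheta(x,v')\dd\sigma\le C\Big(\frac{1+|v|+|v-u|}{|v|+L/R+D|v-u|}\Big)^\vartheta .
\end{equation}

(i) For a wide collision, \eqref{key} is at most $C(\eta D)^{-\vartheta}$. For a reflection, use $\psi_\vartheta\le(1+|v|)^\vartheta(D|Pv|)^{-\vartheta}$, where $P$ projects onto $(x-x_0)^\perp$, and integrate against the Gaussian.

(ii) For a reflection the direction has a bounded density. For a wide collision we have $|v'|\le4\varrho/\eta$. The radial projection of the sphere is at most two-to-one, and its element of solid angle is $4\pi\varrho^2|\sigma\cdot o+\varrho|\,|v'|^{-3}\dd\sigma$. Let $t\le1/2$. The part of the sphere where $|\sigma\cdot o+\varrho|\ge t\varrho$ therefore contributes at most $C\eta^{-3}|S|/t$. The other part is empty unless $|o|\ge\varrho/2$, and then it is a band of measure at most $2t$. Take $t=|S|^{1/2}/8$.

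(iii) Since $|v|+L/R\le D|v|$ and $\vartheta\ge1$, for a narrow collision \eqref{key} is at most $C\psi_\vartheta\,|v|/(|v|+|v-u|)$. Writing $\ell$ for the line of flight, we obtain
\[K_\eta\psi_\vartheta\le C\psi_\vartheta\int_\ell\int_{|v-u|<\eta(1+|v|)}\frac{|v-u|}{|v|+|v-u|}\,G(\cdot,u)\dd u .
\]
If $|v|\ge\sqrt\eta$, the fraction is at most $2\sqrt\eta$. Otherwise $|u|\le3\sqrt\eta$, so $1\le\chi(3\sqrt\eta)w(u)$. In both cases we conclude from $\N(G)\le M$.
\end{proof}

\begin{lemma}\label{life}
$K^n\zeta\le Ce^{-cn}\zeta$ for all $n$. The same holds for the chain $\tilde K$ in which $\sigma$ is uniform on the hemisphere $\{\sigma\cdot(v-u)\ge0\}$.
\end{lemma}

\begin{proof}
We use Lemma \ref{one} with $R=\infty$. For $\tilde K$ its bounds hold with an extra factor $2$. Fixing $\eta$ small gives $K\zeta\le\frac12\zeta+C_1$, and hence $K^2\zeta\le\frac14\zeta+\frac32C_1$. We may take $C_1\ge1$.

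If $\zeta(v)\le12C_1$, then $|v|\ge c$. By \eqref{thick} the particle reaches the wall without collision with probability at least $c$. If it is reflected, then with probability at least $c$ it gets a speed at least $1$ and reaches the wall again without collision. So $K^21\le1-p_0$ at such states, for some $p_0\ge c$.

Let $h=1+a\zeta$ with $a=p_0/(9C_1)$. Where $\zeta\le12C_1$ we get $K^2h\le1-p_0/2$. Elsewhere $K^2h\le1+\frac38a\zeta$. Since $\zeta\ge1$, in both cases $K^2h\le(1-c)h$. As $h$ is comparable to $\zeta$, the lemma follows.
\end{proof}

\begin{proposition}\label{lin}
For $0\le j_0\in L^1(\partial\Omega)$, problem \eqref{L} has exactly one solution with $q,j\ge0$ integrable. It is the increasing limit of $H^n=\T_\nu(q^n,j^n)$, where $q^0=0$, $j^0=j_0$ and
\[
q^{n+1}=Q_+(G,H^n),\qquad j^{n+1}=j_0+\J\T_\nu(q^n,0).
\]
Moreover
\begin{equation}\label{L1}
\iint q+\int j\le C\int j_0,\qquad\int\cP_\nu j=\int j_0,\qquad C\N(H^0)\ge\iint H^0\ge c\int j_0 .
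\end{equation}
\end{proposition}

\begin{proof}
To $(q,j)$ associate the measure $\Pi=q\dd x\dd v+j\mu_x|n\cdot v|\dd S_x\dd v$ on states. Let $\Pi_0$ be the measure of $(0,j_0)$. By Fubini's theorem and \eqref{chord}, the function $H=\T_\nu(q,j)$ satisfies
\begin{equation}\label{occ}
\iint H\varphi\dd x\dd v=\int\int_0^{\tf}e^{-\int_0^s\nu(x+s'v,v)\dd s'}\varphi(x+sv,v)\dd s\dd\Pi(x,v).
\end{equation}
Together with \eqref{weak}, this shows that $\Pi K$ is the measure of $\big(Q_+(G,H),\J\T_\nu(q,0)\big)$. The points of removal have density $\cP_\nu j$.

Thus \eqref{L} says $\Pi=\Pi_0+\Pi K$. By Lemma \ref{life}, $K^n1\to0$ pointwise, so a finite solution must equal $\sum_n\Pi_0K^n$. This series converges, with $\int\zeta\dd\Pi\le C\int\zeta\dd\Pi_0\le C\int j_0$, and its partial sums give the $H^n$. Every particle is eventually removed, so $\int\cP_\nu j=\int j_0$. Finally, states in $\gamma_-$ with $1\le|v|\le2$ and $|n\cdot v|\ge|v|/2$ have $\tf\ge c$. The last bounds follow from \eqref{occ} and \eqref{thick}.
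\end{proof}

\section{Non-concentration Estimate}

We may assume $\|j_0\|_\infty=1$. Fix $x_0\in\bar\Omega$, and write $B_R=B_R(x_0)$. Let $\Pi=\sum\Pi_0K^n$ as above. We split it according to the event that produced the state:
\[
\Pi=\Pi_0+\Pi_{\rm wall}+\Pi_{\rm wide}+\Pi_{\rm narrow},\qquad\Pi_{\rm narrow}=\Pi K_\eta .
\]
The measures $\Pi_{\rm wall}$ and $\Pi_{\rm wide}$ are mixtures of spread laws. Let $Z$ be the spatial marginal of $\Pi_{\rm wide}+\Pi_{\rm narrow}$. It counts collisions and does not depend on $\eta$. The quantity that we estimate is
\[
\Phi(R)=\int\psi\dd\Pi\le\int\zeta\dd\Pi\le C .
\]
By Lemma \ref{one}(i) and \eqref{psi},
\begin{equation}\label{init}
\int\psi\dd\Pi_0\le C\int_{\partial\Omega}D^{-4/3}\dd S\le CR^{4/3},\qquad\int D^{-4/3}\dd\Pi\le\Phi(R).
\end{equation}

\begin{lemma}\label{aim}
$\Phi(R)\le CR^{4/3}+C\int D^{-4/3}\dd Z$.
\end{lemma}

\begin{proof}
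A wall reflection at $z$ is preceded by a collision state whose line passes through $z$. At that state $\psi\ge D(z)^{-4/3}$. So Lemma \ref{one}(i) gives
\[
\int\psi\dd\Pi_{\rm wall}\le C\int\psi\dd(\Pi_{\rm wide}+\Pi_{\rm narrow}),
\]
with $C$ independent of $\eta$. By Lemma \ref{one} and \eqref{init},
\[
\Phi(R)\le CR^{4/3}+C_\eta\int D^{-4/3}\dd Z+C\epsilon(\eta)\Phi(R).
\]
Fix $\eta$ so small that the last term is absorbed.
\end{proof}

\begin{lemma}\label{thin}
For every $\eps>0$ there is $\tau>0$, independent of $x_0$, $R$ and $G$, such that
\[
\int_{B_{2R}}\omega_G\le\tau R^2\quad\Longrightarrow\quad Z(B_R)\le\eps\Phi(R)+C_\eps R^{4/3}.
\]
\end{lemma}

\begin{proof}
\textit{Step 1. Short and long flights.} Let $X_0,X_1,\dots$ be the positions of the chain started from $\Pi_0$. Then $Z(B_R)$ is the expected number of $n$ with $X_n\in B_R\cap\Omega$. Fix an integer $p$. Call the flight from $X_l$ to $X_{l+1}$ \emph{long} if $|X_{l+1}-X_l|>R/p$, and \emph{short} otherwise. For such an $n$, consider the last $\min\{n,p\}$ flights. There are three cases.

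(a) All are short and $n\ge p$. Then $X_{n-p}\in B_{2R}$, and the particle survives $p$ more steps. By Lemma \ref{life} and \eqref{psi}, these $n$ contribute at most
\[
\int_{\{x\in B_{2R}\}}K^p1\dd\Pi\le Ce^{-cp}\Phi(R).
\]

(b) All are short and $n<p$. Then $X_0\in B_{2R}$, and these $n$ contribute at most $CpR^{4/3}$.

(c) There is a last long flight, from $X_l$ to $X_{l+1}$. Then $X_{l+1},\dots,X_n\in B_{2R}$. Either $X_{l+1}$ is a collision, or it is a reflection and $X_{l+2}$ is a collision, because two reflections are never consecutive. Each $l$ arises from at most $p$ values of $n$.

Let $\Theta(x,v)$ be the probability that the flight from $(x,v)$ is long, ends in $B_{2R}$, and either ends in a collision or is followed by a flight ending in a collision in $B_{2R}$. We have shown
\begin{equation}\label{count}
Z(B_R)\le Ce^{-cp}\Phi(R)+CpR^{4/3}+p\int\Theta\dd\Pi .
\end{equation}
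Since $\Theta$ vanishes unless $b\le2R$, we have $\Theta\le3^\vartheta\psi_\vartheta$.

\textit{Step 2. Long flights from a spread law.} Fix $x$. Let $z(e)$ be the first boundary point on the ray $x+se$, $s>0$. Let $h(z)$ be the probability that a particle reflected at $z$ next collides in $B_{2R}$. By \eqref{thick}, $\Theta(x,v)\le(1+1/|v|)\Theta_0(v/|v|)$, where
\[
\Theta_0(e)=\int_{R/p}^\infty(\omega_G\mathbf 1_{B_{2R}})(x+se)\dd s+h(z(e))\mathbf 1_{|z(e)-x|>R/p}.
\]
By \eqref{chord}, $\int_{\partial\Omega}h\dd S\le C\int_{B_{2R}}\int e^{-c|v|^2}\nu\le C\tau R^2$. At a distance greater than $R/p$, solid angle is at most $(p/R)^2$ times area. Hence $\int_{\Sp}\Theta_0\le Cp^2\tau$.

Let $\tau\le1$, and let $\pi$ be a spread law at $x$. By Lemma \ref{one}(i) with $R=\infty$, the set $\{|v|\le\tau^{1/4}\}$ has $\pi$-measure at most $C_\eta\tau^{1/3}$. By Lemma \ref{one}(ii) and Chebyshev's inequality, the set $\{\Theta_0(v/|v|)>\tau^{1/2}\}$ has $\pi$-measure at most $C_\eta p\,\tau^{1/4}$. Outside these sets $\Theta\le2\tau^{1/4}$. So $\int\Theta\dd\pi\le C_{\eta,p}\tau^{1/4}$.

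Lemma \ref{one}(i) with $\vartheta=7/5$ also gives $\int\Theta\dd\pi\le C_\eta D(x)^{-7/5}$. We combine the two bounds with exponents $1/21$ and $20/21$:
\[
\int\Theta\dd\pi\le C_{\eta,p}\,\tau^{1/84}D(x)^{-4/3}.
\]

\textit{Step 3.} We use this bound for $\Pi_{\rm wall}+\Pi_{\rm wide}$, and $\Theta\le C\psi$ for $\Pi_0+\Pi_{\rm narrow}$. By \eqref{init}, Lemma \ref{one}(iii) and \eqref{count},
\[
Z(B_R)\le\big(Ce^{-cp}+Cp\,\epsilon(\eta)+C_{\eta,p}\tau^{1/84}\big)\Phi(R)+CpR^{4/3}.
\]
Choose $p$, then $\eta$, then $\tau$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{nc}}]
Let $R_i=2^{1-i}\operatorname{diam}\Omega$ and $y_i=2^{4i/3}\Phi(R_i)$. Then $y_0\le C$. Since $\Phi$ is nondecreasing, $y_i\le2^{4/3}y_{i-1}$. By \eqref{thick},
\[
\sum_{i\ge0}R_i^{-2}\int_{B_{2R_i}}\omega_G\le C\,I\omega_G(x_0)\le C .
\]
So the hypothesis of Lemma \ref{thin} holds at all scales $R_i$ except at most $C/\tau$ of them. At the exceptional scales we use $Z(B_R)\le C\Phi(R)$, which follows from \eqref{init}. Put $\eps_i=1$ at these scales and $\eps_i=\eps$ at the others. Lemma \ref{aim} gives
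\[
y_l\le C+C\sum_{i=0}^l2^{4i/3}Z(B_{R_i})\le C_\eps(1+l)+C\sum_{i=1}^l\eps_i\,y_{i-1},
\]
where the last constant is independent of $\eps$. By the discrete Gronwall inequality,
\[
y_l\le C_\eps(1+l)\prod_{i=1}^l(1+C\eps_i)\le C_\eps(1+l)\,e^{C\eps l+C/\tau}.
\]
Fix $\eps$ with $C\eps<\frac1{12}\log2$. Then $\Phi(R)\le CR^{5/4}$ for all $R$.

A flight spends time at most $2R/|v|$ in $B_R$, and none unless $b\le R$. Also $w(v)/|v|\le C\zeta(v)$. So \eqref{occ} and \eqref{psi} give $\int_{B_R}\omega_H\le CR\,\Phi(R)\le CR^{9/4}$.
\end{proof}

\section{Regularity at Finite Optical Thickness}

By Proposition \ref{lin} and Lemma \ref{wall}, there is a constant $A_*$ such that $\cP_\nu j\le A_*$ whenever $\N(G)\le M$ and $\int j_0=1$. Call $(G,j_0)$ \emph{normalized} if
\[
\N(G)\le M,\qquad 0\le j_0\le A_*,\qquad\int j_0=1 .
\]
By \eqref{L1} there is a constant $\bar\lambda$ such that $M/\N(H^0)\le\bar\lambda$ for all normalized pairs.

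Let $F\not\equiv0$ be a solution with $\N(F)\le M$ and wall flux $\J F$. Then $F$ solves \eqref{L} with background $G=F$ and source $\cP_\nu\J F$. By uniqueness $\lambda=\int\cP_\nu\J F$ is positive. Hence
\begin{equation}\label{norm}
F=\lambda H,\qquad\text{$H$ solves \eqref{L} for the normalized pair }\big(F,\lambda^{-1}\cP_\nu\J F\big),
\end{equation}
and \eqref{L1} gives $\lambda\le\bar\lambda$ and $\lambda\le Cm(F)$.

\begin{lemma}\label{imp}
Let $(G,j_0)$ be normalized, let $H$ solve \eqref{L}, and let $0<\lambda\le\bar\lambda$. Suppose
\[
0\le f\le\lambda H,\qquad0\le g\le G,\qquad\N(f)\le M,\qquad\|f\|_k,\|g\|_k\le A .
\]
Put $q^\sharp=Q_+(g,f)$, $j^\sharp=\lambda j_0+\J\T_\nu(q^\sharp,0)$ and $f^\sharp=\T_\nu(q^\sharp,j^\sharp)$. Then for every $\eps>0$
\begin{align}
\|j^\sharp\|_\infty+\|\omega_{f^\sharp}\|_\infty&\le\eps A+C_{k,\eps}\lambda,\label{imp1}\\
\|f^\sharp\|_k&\le\frac{3C_0M}kA+C_k\big(\lambda+\|\omega_f\|_\infty\big).\label{imp2}
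\end{align}
If in addition $f\le f^\sharp$, then
\begin{equation}\label{imp3}
\|f\|_k\le\frac{4C_0M}kA+C_k\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Theorem \ref{nc}, summed over dyadic shells, gives $\int_{B_r(x)}\omega_f(y)|x-y|^{-2}\dd y\le C\lambda r^{1/4}$ for $x\in\bar\Omega$. By \eqref{L1}, $\iint q^\sharp\le C\lambda$. So \eqref{Qc} gives $\int_\Omega\omega_f\omega_g\le C\eps'A+C_{\eps'}\lambda$ for any $\eps'>0$.

Let $h(y)=\sup_v\la v\ra^4q^\sharp(y,v)$. We apply \eqref{Qb}, and use $\omega_g\le CA$ inside $B_r(x)$:
\[
Ih(x)\le4\pi M\eps A+C_{k,\eps}\Big\{\bar\lambda r^{1/4}A+r^{-2}\big(\eps'A+C_{\eps'}\lambda\big)\Big\}.
\]
Choosing $r$ and then $\eps'$, we get $\sup Ih\le C\eps A+C_{k,\eps}\lambda$. By \eqref{polar}, $\int w\,\T_\nu(q^\sharp,0)\dd v\le C\,Ih$ on $\bar\Omega$. This also bounds $\J\T_\nu(q^\sharp,0)$, and \eqref{imp1} follows after renaming $\eps$.

Integrating \eqref{Qa} along the line of flight gives
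\[
\|f^\sharp\|_k\le C_k\|j^\sharp\|_\infty+\frac{2C_0M}kA+C_kM\|\omega_f\|_\infty .
\]
With \eqref{imp1} this proves \eqref{imp2}. If $f\le f^\sharp$, then \eqref{imp1} also bounds $\omega_f$, which gives \eqref{imp3}.
\end{proof}

We fix $k_M=\max\{8,8C_0M\}$.

\begin{proposition}\label{bdd}
The conclusions of Theorem \ref{reg} hold for every solution with $\N(F)\le M$ and $\|F\|_{k_M}<\infty$.
\end{proposition}

\begin{proof}
Let $k=k_M$ and $F\not\equiv0$. We use \eqref{norm}, and write $j=\J F$.

\textit{Step 1. A weighted bound.} Apply Lemma \ref{imp} with $f=g=F$ and $A=\|F\|_k$. Then $f^\sharp=F$, so $\|F\|_k\le\frac12\|F\|_k+C\lambda$. Hence $\|F\|_k$, $\omega_F$, $j$ and $m(F)$ are at most $C\lambda$. In particular $m(F)$ is comparable to $\lambda$.

\textit{Step 2. Gaussian tail.} For $a\ge0$ and $l>0$ let $\varphi(v)=\exp(a\min\{|v|^2,l\})$, and put $A(a)=\|\varphi F\|_k$. For fixed $l$ this is finite and continuous in $a$. By \eqref{energy}, $\varphi\,Q_+(F,F)\le Q_+(\varphi F,\varphi F)$. Since $\varphi-1\le a|v|^2\varphi$, we have $\omega_{\varphi F}\le\omega_F+CaA(a)$.

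So there is $c_1>0$ such that $aA(a)\le c_1\lambda$ implies $\N(\varphi F)\le2M$ and $\omega_{\varphi F}\le C\lambda$. Assume also $a\le1/(8\max T)$. Then \eqref{Qa}, integrated along lines, gives
\[
A(a)\le\frac{4C_0M}kA(a)+C_2\lambda,\qquad\text{so}\qquad A(a)\le2C_2\lambda .
\]
By continuity this holds for all $a\le\min\{c_1/(4C_2),1/(8\max T)\}$. Letting $l\to\infty$, we get $F\le C\lambda|v|^{-1}e^{-c|v|^2}$.

\textit{Step 3. Lower bound and small velocities.} Since $j\ge\cP_\nu j$, Lemma \ref{wall} gives $j\ge c\lambda$. By \eqref{thick}, $F\ge c\lambda e^{-C|v|^2}$ for $|v|\ge1$. It follows that $\nu_F\ge c\lambda$ everywhere. For $|v|\le1$ we also have $\nu_F\le C\lambda$ and $c\lambda^2\le Q_+(F,F)\le C\lambda^2$. The lower bound here comes from the region $2\le|y|,|z|\le3$ in \eqref{carl}.

Since $E(\tb)+\int_0^{\tb}E\nu_F\dd s=1$, the number $F(x,v)$ is an average of values of $j\mu$ and of $Q_+(F,F)/\nu_F$. Thus $c\lambda\le F\le C\lambda$ for $|v|\le1$. This proves \eqref{harnack} almost everywhere.

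\textit{Step 4. Continuity.} The pair $(\nu,q)=(\nu_F,Q_+(F,F))$ is admissible. By Lemma \ref{stab}, $j=\cP_\nu j+\J\T_\nu(q,0)$ is continuous, and then $x\mapsto\T_\nu(q,j)(x,\cdot)$ is continuous into $L^1(w\dd v)$. By Lemma \ref{gain}, $\nu$ and $q$ have versions that are continuous on $\bar\Omega\times\R^3$. With these versions, $\T_\nu(q,j)$ is continuous outside $\mathfrak S$ for $v\ne0$. As $(x',v)\to(x,0)$ with $x\in\Omega$, we have $\tb\to\infty$. Since $\nu\ge c\lambda$, the function tends to $q(x,0)/\nu(x,0)$, which we take as its value there.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{reg}}]
Let $F\not\equiv0$ and $\N(F)\le M$. We use \eqref{norm}, with $\nu=\nu_F$. By Proposition \ref{bdd} it suffices to show that $\|F\|_k<\infty$ for some $k\ge k_M$. In this proof constants may depend on $F$. Put
\[
\beta_k(A)=\iint\nu\,(F-AW_k)_+\dd x\dd v .
\]

\textit{Step 1. There is $\alpha>0$, independent of $k$, with $\beta_k(A)\le C_kA^{-\alpha}$ for $A\ge1$.} We first check that
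\begin{equation}\label{hemi}
Q_\flat(F,W_4)\le C\la v\ra^{-4}\int\la u\ra^3F(x,u)\dd u .
\end{equation}
For $|v|\le2$ this follows from \eqref{flat}. For $|v|\ge2$, let $u=v+z$ and let $Y=|z|^{-1}\int_{y\perp z,\,|y|\le|z|}W_4(v+y)\dd y$.
\begin{itemize}
\item If $|u|\le|v|/2$, then $|z|\ge|v|/2$, and $|v+y|\ge|v|/2$ by \eqref{energy}. So $Y\le C|v|^{-4}$.
\item If $|z|\le|v|/2$, then again $|v+y|\ge|v|/2$, and $Y\le C|z||v|^{-5}\le C|v|^{-4}$.
\item Otherwise $Y\le C/|v|\le C\la u\ra^3|v|^{-4}$.
\end{itemize}
This proves \eqref{hemi}.

The chain $\tilde K$ of Lemma \ref{life}, with background $F$, has the gain term $2Q_\flat(F,\cdot)$. Since $2Q_\flat(F,F)=Q_+(F,F)$, the proof of Proposition \ref{lin} shows that $F$ is the increasing limit of the corresponding iterates $\tilde H^n$, with source $\lambda j_0$. By Lemma \ref{life} and \eqref{occ},
\[
\iint\nu\,(F-\tilde H^n)\le Ce^{-cn}.
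\]
We have $\N(\la v\ra^2F)<\infty$ and $\int|v|W_4\dd v<\infty$. So \eqref{hemi} gives $\|\tilde H^{n+1}\|_4\le C(1+\|\tilde H^n\|_4)$, and $\|\tilde H^n\|_4\le C^{n+1}$. Hence $\beta_4(A)\le CA^{-2\alpha}$ for some $\alpha\in(0,1/2]$.

Finally, $AW_k\ge A^{1/2}W_4$ where $\la v\ra^k\le A^{1/2}$. Therefore
\[
\beta_k(A)\le\beta_4(A^{1/2})+A^{-1/2}\iint\la v\ra^k\nu F\le C_kA^{-\alpha}.
\]

\textit{Step 2. With $\delta=4C_0M/k$, there is $A'>0$ such that $\beta_k(\delta A+A')\le6\beta_k(A)$ for all $A>0$.} Let $0\le f\le F$ with $\|f\|_k\le A$. Define $f^\sharp$ as in Lemma \ref{imp}, with $g=f$. Then
\[
F-f^\sharp=\T_\nu\big(q',\J\T_\nu(q',0)\big),\qquad q'=Q_+(F+f,F-f)\ge0 .
\]
By \eqref{occ}, $\iint\nu(F-f^\sharp)$ is the mass of those particles emitted by $q'$ that collide, either at once or after one reflection. So by \eqref{weak}
\begin{equation}\label{bad}
\iint\nu\,(F-f^\sharp)\le\iint q'\le2\iint\nu\,(F-f).
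\end{equation}

Take $f_1=\min\{F,AW_k\}$ and $f_2=\min\{f_1,f_1^\sharp\}$. By \eqref{bad}, $\iint\nu(F-f_2)\le3\beta_k(A)$, and then $\iint\nu(F-f_2^\sharp)\le6\beta_k(A)$. By \eqref{imp1} for $f_1$, we have $\omega_{f_2}\le\eps A+C_{k,\eps}$. So \eqref{imp2} for $f_2$, with $\eps$ small, gives $f_2^\sharp\le(\delta A+A')W_k$. This proves the claim.

\textit{Step 3.} Choose $k\ge k_M$ so large that $6(2\delta)^\alpha<1$, and put $A_n=2A'(2\delta)^{-n}$. Then $\delta A_{n+1}+A'\le A_n$. By Steps 1 and 2, as $n\to\infty$,
\[
\beta_k(A_0)\le6^n\beta_k(A_n)\le C_k\big(6(2\delta)^\alpha\big)^n\to0 .
\]
Since $\nu(x,\cdot)>0$ whenever $F(x,\cdot)\not\equiv0$, we conclude that $F\le A_0W_k$.
\end{proof}

\section{Existence for Arbitrary Wall Data}

\begin{proof}[\textbf{Proof of Theorem \ref{ex}}]
Let $k=k_M$. Let $C_3$ be the constant $C_k$ in \eqref{imp3}, and put $A_0=2C_3\bar\lambda$.

\textit{Step 1. Bounds for the linear problem.} Let $(G,j_0)$ be normalized, with $\|G\|_k\le A_0$. The iterates of Proposition \ref{lin} have $\|H^n\|_k<\infty$, by Lemma \ref{gain} and induction. Put $\lambda_n=M/\N(H^n)\le\bar\lambda$, and apply Lemma \ref{imp} with $\lambda=\lambda_n$, $f=\lambda_nH^n$ and $g=G$. The iteration is increasing, so $f\le f^\sharp$. By \eqref{imp3},
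\[
\|f\|_k\le\tfrac12\max\{\|f\|_k,A_0\}+\tfrac12A_0,\qquad\text{so}\qquad\|f\|_k\le A_0 .
\]
By \eqref{imp1}, $M=\N(f)\le(\eps A_0+C_\eps\lambda_n)\operatorname{diam}\Omega$. With $\eps$ small this gives $\lambda_n\ge c$. Letting $n\to\infty$, we obtain
\begin{equation}\label{inv}
\|H\|_k+\|j\|_\infty\le C,\qquad\frac{M}{\N(H)}\|H\|_k\le A_0 .
\end{equation}
Define
\[
\lambda=\min\Big\{\frac M{\N(H)},\frac{m_*}{m(H)}\Big\},\qquad\Psi(G,j_0)=(\lambda H,\cP_\nu j).
\]
Since $v\cdot\nabla_xH=Q_+(G,H)-\nu H$, Lemma \ref{gain} gives $|v\cdot\nabla_x(\lambda H)|\le A_1\la v\ra W_k$ for a constant $A_1$.

Let $\mathcal K$ be the set of normalized pairs with $j_0$ continuous, $\|G\|_k\le A_0$ and $|v\cdot\nabla_xG|\le A_1\la v\ra W_k$. We give the first factor the weak topology of $L^2(\Omega\times\R^3)$, and the second the uniform topology. Then $\mathcal K$ is a nonempty, closed, convex and metrizable product, and its first factor is compact. By \eqref{L1}, \eqref{inv} and Lemma \ref{stab}(iii), $\Psi$ maps $\mathcal K$ into itself.

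\textit{Step 2. Compactness and continuity.} We use the averaging lemma \cite{GLPS}: if $f_n$ and $v\cdot\nabla_xf_n$ are bounded in $L^2(\Omega\times\R^3)$ and $\varphi\in C_c(\R^3)$, then $\int f_n\varphi\dd v$ is relatively compact in $L^2_{\rm loc}(\Omega)$.

Take a sequence $(G_n,j_{0,n})$ in $\mathcal K$, with corresponding solutions $(H_n,q_n,j_n)$. Along a subsequence, $G_n\rightharpoonup G$ and $H_n\rightharpoonup\tilde H$. By the averaging lemma and a diagonal argument, we may assume that these limits hold weakly in $v$ for a.e.\ $x$. By Lemma \ref{gain}, for a.e.\ $x$,
\[
\nu_{G_n}\to\nu=\nu_G,\qquad q_n\to\tilde q=Q_+(G,\tilde H),\qquad\text{locally uniformly in }v .
\]
By Lemma \ref{stab}(i), $\cP_{\nu_{G_n}}j_n-\cP_\nu j_n\to0$ uniformly. With Lemma \ref{stab}(iii), this shows that the second component of $\Psi$ has a relatively compact range.

Suppose now that $(G_n,j_{0,n})\to(G,j_0)$ in $\mathcal K$. By Lemma \ref{stab}(i), $j_n\to\tilde j=j_0+\J\T_\nu(\tilde q,0)$ uniformly. Then $H_n\to\T_\nu(\tilde q,\tilde j)$ in $L^1(w\dd v)$, uniformly in $x$. So $\tilde H$ solves \eqref{L}, and it equals $H$ by Proposition \ref{lin}. The convergence is uniform in $x$, so $\N(H_n)\to\N(H)$ and $m(H_n)\to m(H)$. These limits are positive by \eqref{L1}. Also $\cP_{\nu_{G_n}}j_n\to\cP_\nu j$ uniformly. Thus $\Psi$ is continuous.

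\textit{Step 3.} Replace the second factor of $\mathcal K$ by the closed convex hull of the range of the second component of $\Psi$. This hull is compact. The Schauder--Tychonoff theorem gives a fixed point, so that $G=\lambda H$ and $j_0=\cP_\nu j$. Then
\[
j=\cP_\nu j+\J\T_\nu(q,0)=\J H,\qquad G=\T_{\nu_G}\big(Q_+(G,G),\lambda j\big).
\]
Hence $F=G$ is a solution. It has the required normalization by the definition of $\lambda$. Since $\N(F)\le M$ and $\|F\|_k\le A_0$, Proposition \ref{bdd} applies.
\end{proof}

\end{document}
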